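\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title[Strong exceptional collections without models]{Strong exceptional collections in triangulated categories without models}
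\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Bondal and Kapranov, an enhanced triangulated category with a full strong exceptional collection is the bounded derived category of the endomorphism algebra of the collection. We show that this is false without the enhancement. Over every perfect field of characteristic two we construct a Hom-finite triangulated category which has a full strong exceptional collection and is neither algebraic nor topological. It is obtained from a derived category by changing the distinguished triangles, using a root of a trace attached to the sixteenth power of the Serre functor.
\end{abstract}

\maketitle

\section{Introduction}
Exceptional collections go back to Beilinson's description of coherent sheaves on projective space \cite{Be}. Let $\cT$ be a Hom-finite triangulated category over a field $k$. Objects $E_1,\dots,E_r$ form a {\em full strong exceptional collection} if they generate $\cT$ and
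\[
\End(E_a)=k,\qquad \Hom(E_a,E_b)=0\ \ (a>b),\qquad \Hom(E_a,E_b[i])=0\ \ (i\neq0).
\]
Put $A=\End(\bigoplus_a E_a)$. Bondal \cite{Bo} proved that $\cT$ is triangle equivalent to $D^b(\modd A)$ when $\cT$ is a derived category, and Bondal and Kapranov \cite{BK} proved it when $\cT$ has a dg enhancement. The theorem also holds for algebraic \cite{Ke} and topological \cite{SS} triangulated categories, and Lorenzin \cite{Lo} extended it to categories in which all hearts have realization functors. Its statement mentions only the triangulated structure, but each of these proofs uses more. To our knowledge it has remained open whether the theorem follows from Verdier's axioms alone.

There were reasons to expect that it does. Hereditary triangulated categories are always algebraic, see \cite[Section 3]{CR}. Derived equivalences between directed algebras are standard \cite{AR,Ch}, although this fails for general algebras \cite{HXZ}. Triangulated categories without models were constructed in \cite{MSS,RV,HL}, but we know of no earlier example with a full strong exceptional collection. In this paper we give one.

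\begin{theorem}\label{1.1}
Let $k$ be a perfect field of characteristic $2$. There is a Hom-finite $k$-linear triangulated category $\cT$ with a full strong exceptional collection $E_1,\dots,E_{114}$ which is neither algebraic nor topological. In particular $\cT$ is not triangle equivalent to $D^b(\modd A)$, where $A=\End(\bigoplus_a E_a)$.
\end{theorem}

The field may be algebraically closed. Our construction uses the characteristic in an essential way, and we leave open whether there are examples in other characteristics.

As a category with shift, $\cT$ is $D^b(\modd A)$, and only the distinguished triangles are changed. They are given by the following general construction. We refer to Section 2 for directed algebras, invariant traces and the complex $V(t)$ of a triangle $t$.

\begin{theorem}\label{1.2}
Let $A$ be a directed algebra over a perfect field of characteristic $2$, and let $\nu$ be the Serre functor of $\cD=D^b(\modd A)$. Let $N=3m+1$ be a power of $2$, and let $\tau$ be an invariant $\nu^N[-m]$-trace which vanishes on all shifts of projective modules. Then $\cD$ has a triangulation $\Delta_\tau$ with the following properties.
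\begin{itemize}
\item[(1)] A triangle with a term in some $(\proj A)[j]$ belongs to $\Delta_\tau$ if and only if it is distinguished in the usual sense.
\item[(2)] Suppose that there are a distinguished triangle $t$, with complex $V=V(t)$, and a chain map $(\varphi^i:V^i\to\nu V^{i-1})_i$ such that
\begin{equation}\label{witness}
\tau\big(\nu^N(d)\circ\nu^{N-1}(\varphi^{1-N})\circ\cdots\circ\nu(\varphi^{-1})\circ\varphi^0\big)\neq0 .
\end{equation}
Then no triangle functor $\cD\to(\cD,\Delta_\tau)$ is the identity on $\proj A$.
\end{itemize}
\end{theorem}

Our construction has some resemblance to the method of Ebrahimi and Nasr-Isfahani \cite{EN} for $n$-exact categories. They study a long exact sequence through the effaceable functor which it presents and through its Yoneda class, obtain higher classes by splicing, and compare sequences by effacing one term at a time. In a triangulated category every finitely presented functor is presented by a triangle, and by Heller \cite{He} a triangulation amounts to a natural choice of $3$-fold Yoneda extensions of these functors. We change this choice. Splicing $m$ of the extensions allows us to apply $\tau$ to an $N$th power, and in characteristic $2$ the $N$th root of the result is linear. Term-by-term effacement then shows that no equivalence undoes the change.

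Two ideas are borrowed. Changing Heller's isomorphism by a central element of the stable functor category is the method of He and Le \cite{HL}, who study the resulting obstruction to the octahedral axiom; see also \cite{CILLSZ,DM} for pretriangulated categories in which that axiom fails. Dualizing a $p$th power map to obtain central elements is familiar from K\"ulshammer's work on symmetric algebras \cite{Ku}.

The paper is organized as follows. Section 2 collects facts on traces and exact complexes. In Section 3 we construct $\Delta_\tau$. In Section 4 we compare it with the usual triangulation and prove Theorem \ref{1.2}. In Section 5 we construct an algebra and a trace satisfying \eqref{witness}, and we prove Theorem \ref{1.1}.

\subsection{Notation}
Throughout, $k$ is a perfect field of characteristic $2$, so no signs occur. Algebras are finite dimensional, modules are right modules, and $(-)^*=\Hom_k(-,k)$. The shift of a derived category is written $\Sigma$ or $[1]$. We omit shifts from the names of morphisms when the source and target are clear.

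\section{Preliminaries}
In this section we fix our terminology for traces, recall Heller's description of triangulations, and record some elementary facts on mapping cones.

\subsection{Traces}
An algebra $A$ is {\em directed} if it is basic and its indecomposable projective modules $E_1,\dots,E_r$ can be ordered so that $\End(E_a)=k$ and $\Hom(E_a,E_b)=0$ for $a>b$. It then has finite global dimension. We identify $\cD=D^b(\modd A)$ with $K^b(\proj A)$, and we write $\Delta$ for its usual triangulation.

\begin{definition}
Let $M$ be a $k$-linear endofunctor of a $k$-linear additive category. An {\em $M$-trace} is a family of linear forms $\tau:\Hom(X,MX)\to k$ such that $\tau(gf)=\tau(M(f)g)$ for all $f:X\to Y$ and $g:Y\to MX$.
\end{definition}

The value of a trace on a matrix is the sum of its values on the diagonal entries. The Serre functor $\nu=-\otimes^L_AA^*$ of $\cD$ has a $\nu$-trace $\tr$ for which the pairings $(f,g)\mapsto\tr(gf)$ are perfect \cite{Ha}. A $\nu^N[-m]$-trace $\tau$ is called {\em invariant} if $\tau(\nu\psi)=\tau(\psi)$ for all $\psi$.

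\subsection{Exact complexes}
A complex $V=(V^i,d)_{i\in\mathbb Z}$ of objects of $\cD$ is {\em exact} if $\Hom(X,V)$ is exact for all $X\in\cD$. By Serre duality $\Hom(V,X)$ is then exact too. Let $\cS$ be the homotopy category of exact complexes. It is triangulated, with shift $V\sh1^i=V^{i+1}$, and the functors $\Sigma$ and $\nu$ act on it termwise.

Exact complexes are the complete resolutions in the Frobenius category of finitely presented functors on $\cD$, so $\cS$ is the stable category of these functors. In particular $\cS$ is Hom-finite and idempotent complete, and for each $i$ the map $x\mapsto x^i$ induces an isomorphism
\begin{equation}\label{onecomp}
\cS(V,V')\cong\{a:V^i\to V'^i\mid dad=0\}/\{db+cd\}.
\end{equation}

A sequence $t:X\to Y\to Z\to\Sigma X$ gives a sequence $V(t)$ with $V^{3i}=\Sigma^iX$, $V^{3i+1}=\Sigma^iY$ and $V^{3i+2}=\Sigma^iZ$. Thus $V(t)\sh3=\Sigma V(t)$. We call $t$ {\em exact} if $V(t)$ is an exact complex. By \eqref{onecomp}, every object of $\cS$ is isomorphic to $V(t)$ for some $t\in\Delta$. A {\em pretriangulation} is a class of triangles satisfying Verdier's axioms, except possibly the octahedral one.

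\begin{theorem}[{\cite[Theorem 16.4]{He}, see also \cite[Section 3]{GKO}}]\label{heller}
The pretriangulations of $(\cD,\Sigma)$ are in bijection with the natural isomorphisms $\theta_V:V\sh3\to\Sigma V$ on $\cS$ such that $\theta_{V\sh1}=\theta_V\sh1$. The pretriangulation attached to $\theta$ consists of the exact $t$ for which $\theta_{V(t)}$ is the identity in $\cS$.
\end{theorem}

From now on $\theta$ corresponds to $\Delta$. Since $\nu$ is a triangle functor, $\theta_{\nu V}=\nu\theta_V$. We use the octahedral axiom in the following form.

\begin{theorem}[{\cite[Theorem 1.8]{Ne}}]\label{neeman}
A pretriangulation satisfies the octahedral axiom if and only if every commutative square between the first morphisms of two distinguished triangles extends to a morphism of triangles whose mapping cone is distinguished.
\end{theorem}

\subsection{Triangular morphisms}
For a chain map $f:V_1\to V_2$ of exact complexes, write $\Cone f=V_1\sh1\oplus V_2$, with canonical maps $\beta:V_2\to\Cone f$ and $\gamma:\Cone f\to V_1\sh1$. Let $f':V'_1\to V'_2$ be another chain map. A morphism $x\in\cS(\Cone f,\Cone f')$ is {\em triangular over} $(x_1,x_2)$ if it is represented by a chain map
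\[
\begin{pmatrix}x_1\sh1&0\\ h&x_2\end{pmatrix}.
\]
This depends only on the homotopy classes of $x_1$ and $x_2$. Sums and composites of triangular morphisms are triangular. We also need the following facts.
\begin{itemize}
\item[(T1)] If $x_2f=f'x_1$ in $\cS$, then the morphisms triangular over $(x_1,x_2)$ form a coset of $\beta'\,\cS(V_1\sh1,V_2')\,\gamma$. If $x_1$ and $x_2$ are invertible, then these morphisms have triangular inverses.
\item[(T2)] If $\gamma'x\beta=0$, then $x$ is triangular over some pair.
\end{itemize}
The first follows by matrix multiplication. For the second, $x\beta$ is homotopic to a map into $V_2'$, and we extend the homotopy by zero on $V_1\sh1$.

\begin{lemma}\label{thetatri}
For every $f:V_1\to V_2$, the morphism $\theta_{\Cone f}$ is triangular over $(\theta_{V_1},\theta_{V_2})$.
\begin{proof}
By (T1) and the naturality of $\theta$, the claim depends only on the isomorphism class of the arrow $f$ in $\cS$. By \eqref{onecomp} and Theorem \ref{neeman}, we may therefore assume that $f$ comes from a morphism of distinguished triangles with distinguished mapping cone. Then $\theta_{V_1}$, $\theta_{V_2}$ and $\theta_{\Cone f}$ are identities.
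\end{proof}
\end{lemma}

Let $\tau$ be an $M$-trace on $\cD$, where $M=\nu^a[b]$. For a chain map $\psi:V\to MV\sh{-1}$ put
\[
\widehat\tau(\psi)=\tau\big(M(d)\psi^i\big).
\]
We write $G=\nu\sh{-1}$ and $\Tr=\widehat{\tr}$.

\begin{lemma}\label{hat}
\begin{itemize}
\item[(1)] The form $\widehat\tau$ is independent of $i$ and is an $M\sh{-1}$-trace on $\cS$.
\item[(2)] If $\psi$ is triangular over $(\psi_1,\psi_2)$, then $\widehat\tau(\psi)=\widehat\tau(\psi_1)+\widehat\tau(\psi_2)$.
\item[(3)] The pairing $\cS(V,V')\times\cS(V',GV)\to k$, $(x,\varphi)\mapsto\Tr(\varphi x)$, is perfect.
\end{itemize}
\begin{proof}
We have $\tau(M(d)\psi^i)=\tau(\psi^{i+1}d)=\tau(M(d)\psi^{i+1})$. If $\psi^i=M(d)h+h'd$, then $\tau(M(d)\psi^i)=\tau(M(d)h'd)=\tau(M(d^2)h')=0$. The trace identity is inherited from $\tau$. This proves (1). Part (2) holds because $M(d)\psi^i$ is a triangular matrix.

For (3), by \eqref{onecomp} and exactness, $x\mapsto dx^0$ identifies $\cS(V,V')$ with
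\[
\{y:V^0\to V'^1\mid dy=0,\ yd=0\}/\{dcd\}.
\]
Under Serre duality the dual of this space is
\[
\{a:V'^1\to\nu V^0\mid \nu(d)ad=0\}/\{\nu(d)b+cd\},
\]
which is $\cS(V',GV)$ by \eqref{onecomp}. The resulting pairing is $\tr(\varphi^1dx^0)=\Tr(\varphi x)$.
\end{proof}
\end{lemma}

\section{Twisting a triangulation by a trace}
In this section we first give a condition under which a central change of $\theta$ preserves the octahedral axiom. Then we show that every trace as in Theorem \ref{1.2} produces such a change.

\begin{proposition}\label{twist}
Let $w$ be a natural endomorphism of the identity functor of $\cS$. Suppose that every $w_V$ is nilpotent, that $w_{V\sh1}=w_V\sh1$, and that $w_{\Cone f}$ is triangular over $(w_{V_1},w_{V_2})$ for every $f:V_1\to V_2$. Then the pretriangulation $\Delta'$ attached to $\theta'_V=\Sigma(1+w_V)\,\theta_V$ is a triangulation.
\begin{proof}
Let $t_1,t_2\in\Delta'$ and $V_i=V(t_i)$, and consider a commutative square between the first morphisms of $t_1$ and $t_2$. Extend it to a morphism of triangles, that is, to a chain map $f:V_1\to V_2$ with $f^{i+3}=\Sigma f^i$. By Lemma \ref{thetatri} and the hypothesis, $\theta'_{\Cone f}$ is triangular over $(\theta'_{V_1},\theta'_{V_2})=(1,1)$. By (T1) it is represented by $\left(\begin{smallmatrix}1&0\\ \ell&1\end{smallmatrix}\right)$, where the maps $\ell^i:V_1^{i+3}\to\Sigma V_2^{i-1}$ commute with the differentials.

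Define $h^i:V_1^i\to V_2^{i-1}$ for all $i\in\mathbb Z$ by
\[
h^0=0,\qquad h^1=0,\qquad h^2=0,\qquad h^{i+3}=\Sigma h^i+\ell^i,
\]
and put $f'=f+dh+hd$. Since $\ell$ commutes with the differentials, $f'^{\,i+3}=\Sigma f'^{\,i}$. Also $f'$ agrees with $f$ in degrees $0$ and $1$. So $f'$ is a morphism of triangles extending the given square. The matrix $\left(\begin{smallmatrix}1&0\\ h&1\end{smallmatrix}\right)$ is an isomorphism $\Cone f\to\Cone f'$, and naturality gives
\[
\theta'_{\Cone f'}=\begin{pmatrix}1&0\\ \Sigma h+\ell+h\sh3&1\end{pmatrix}=1 .
\]
Hence the mapping cone of $f'$ lies in $\Delta'$, and Theorem \ref{neeman} applies.
\end{proof}
\end{proposition}

Now let $N=3m+1$ and $\tau$ be as in Theorem \ref{1.2}, and put $M=\nu^N[-m]$. Composing $m$ shifts of $\theta^{-1}$, which corresponds to splicing $m$ Yoneda extensions, gives a natural isomorphism
\[
\Theta_V:G^NV=\nu^NV\sh{-3m-1}\longrightarrow MV\sh{-1}.
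\]
It satisfies $\Theta_{GV}=G\Theta_V$ and $\Theta_{V\sh1}=\Theta_V\sh1$. It is triangular on mapping cones by Lemma \ref{thetatri}, and it is the identity on $V(t)$ for $t\in\Delta$. For $\varphi\in\cS(V,GV)$ we define
\begin{equation}\label{chi}
\chi(\varphi)=\widehat\tau\big(\Theta_V\circ G^{N-1}\varphi\circ\cdots\circ G\varphi\circ\varphi\big)^{1/N}.
\end{equation}

\begin{lemma}\label{frob}
The maps $\chi$ are linear and form a $G$-trace on $\cS$. Moreover $\chi(\varphi\sh1)=\chi(\varphi)$, and $\chi(\varphi)=\chi(\varphi_1)+\chi(\varphi_2)$ if $\varphi$ is triangular over $(\varphi_1,\varphi_2)$.
\begin{proof}
For $\varphi_1,\dots,\varphi_N\in\cS(V,GV)$ put
\[
b(\varphi_1,\dots,\varphi_N)=\widehat\tau\big(\Theta_V\circ G^{N-1}\varphi_N\circ\cdots\circ G\varphi_2\circ\varphi_1\big).
\]
The trace identity and the naturality of $\Theta$ show that this equals
\[
\widehat\tau\big(\Theta_{GV}\circ G^N\varphi_1\circ G^{N-1}\varphi_N\circ\cdots\circ G\varphi_2\big).
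\]
Since $\tau$ is invariant, $\widehat\tau(G\psi)=\widehat\tau(\psi)$. Therefore $b(\varphi_1,\dots,\varphi_N)=b(\varphi_2,\dots,\varphi_N,\varphi_1)$.

Expand $\chi(\varphi+\varphi')^N$ as a sum over the words of length $N$ in $\varphi$ and $\varphi'$. As $N$ is a power of $2$, the cyclic orbit of a nonconstant word has even size, so it contributes zero. Thus $\chi(\varphi+\varphi')^N=\chi(\varphi)^N+\chi(\varphi')^N$. Taking $N$th roots is additive, and $\chi(c\varphi)=c\chi(\varphi)$ for $c\in k$. So $\chi$ is linear.

The identity $\chi(\varphi x)=\chi(G(x)\varphi)$ follows from \eqref{chi} by moving the first factor $x$ around the trace $\widehat\tau$. Invariance under $\sh1$ follows from Lemma \ref{hat}(1). If $\varphi$ is triangular, then so is the composite in \eqref{chi}, and the last claim follows from Lemma \ref{hat}(2).
\end{proof}
\end{lemma}

By Lemma \ref{hat}(3) there is a unique $w_V\in\cS(V,V)$ such that
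\begin{equation}\label{defw}
\Tr(\varphi w_V)=\chi(\varphi)\qquad\text{for all }\varphi\in\cS(V,GV).
\end{equation}

\begin{proposition}\label{wgood}
The morphisms $w_V$ satisfy the hypotheses of Proposition \ref{twist}. If some term of $V$ lies in $(\proj A)[j]$, then $w_V=0$.
\begin{proof}
For $x:V\to V'$ and $\varphi:V'\to GV$ we have
\[
\Tr(\varphi xw_V)=\chi(\varphi x)=\chi(G(x)\varphi)=\Tr(G(x)\varphi w_{V'})=\Tr(\varphi w_{V'}x).
\]
So $w$ is natural. It commutes with $\sh1$ because $\Tr$ and $\chi$ are invariant under $\sh1$. If $V^i\in(\proj A)[j]$, then computing \eqref{chi} in degree $i$ gives $\chi=0$ on $\cS(V,GV)$. Hence $w_V=0$.

Let $f:V_1\to V_2$ and $V=\Cone f$. Choose $w'$ triangular over $(w_{V_1},w_{V_2})$. By (T1) we must show that $w_V+w'\in\beta\,\cS(V_1\sh1,V_2)\,\gamma$. By Lemma \ref{hat}(3), the annihilator of this subspace consists of the $\varphi:V\to GV$ with $G(\gamma)\varphi\beta=0$. By (T2) such a $\varphi$ is triangular over some $(\varphi_1,\varphi_2)$. Then
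\[
\Tr(\varphi w_V)=\chi(\varphi_1)+\chi(\varphi_2)=\Tr(\varphi_1w_{V_1})+\Tr(\varphi_2w_{V_2})=\Tr(\varphi w'),
\]
as required.

Finally, suppose that some $w_V$ is not nilpotent. By Fitting's lemma we may assume that $V\neq0$ and $w_V$ is invertible. We may also assume that $V=V(t)$, where $t\in\Delta$ has no trivial summands, so that all differentials are radical. By exactness there are a shifted projective module $P$ and a map $a:P\to V^i$ with $da\neq0$. Complete $da$ to a distinguished triangle, and let $V'$ be its complex, indexed so that $V'^i=P$ and $V'^{i+1}=V^{i+1}$. The pair $(a,1)$ extends to a chain map $x:V'\to V$. If $x$ were null-homotopic, we would have $da=dh\,da$ for some $h:V^{i+1}\to V^i$. This is impossible because $1+dh$ is invertible. So $x\neq0$, whereas $w_Vx=xw_{V'}=0$, a contradiction.
\end{proof}
\end{proposition}

We denote by $\Delta_\tau$ the triangulation given by Propositions \ref{twist} and \ref{wgood}.

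\section{Comparison with the usual triangulation}
In this section we show that a functor is trivial as soon as it fixes the projective modules and respects the triangles that begin with a shifted projective module. The argument is a variant of those of Orlov \cite{Or}, Achar and Riche \cite{AR} and Chen \cite{Ch}. We give it in full because our functor is not known to preserve all of $\Delta$. Let $\cD_+$ be the subcategory of objects isomorphic to complexes of projective modules in degrees $\geq0$.

\begin{proposition}\label{rigid}
Let $A$ be directed, and let $\Phi:\cD\to\cD$ be an additive functor which is the identity on $\proj A$, with an isomorphism $\xi:\Phi\Sigma\cong\Sigma\Phi$. Suppose that $\Phi t\in\Delta$ whenever $t\in\Delta$ has its first term in some $(\proj A)[j]$. Then $\Phi t\cong t$ for every triangle $t$ whose four terms lie in $\cD_+$.
\begin{proof}
On shifted projective modules, $\xi$ gives a natural isomorphism $\eta^0:\Phi\to1$. For $1\leq a\leq r$ and $e\in\mathbb Z$ put $P_{re-a}=E_a[-e]$, and let
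\[
\cX_s=\{X\in\cD_+\mid\Hom(P_{s'},X)=0\text{ for all }s'>s\}.
\]
Then $\cX_{-1}=\proj A$ and $\cD_+=\bigcup_s\cX_s$.

Let $s=re-a\geq0$ and $X\in\cX_s$. Complete the evaluation map $p:P=\Hom(P_s,X)\otimes_kP_s\to X$ to a distinguished triangle
\begin{equation}\label{efface}
P\xrightarrow{\ p\ }X\xrightarrow{\ \pi\ }Y\longrightarrow P[1].
\end{equation}
The map $\Hom(P_s,p)$ is bijective, and both $Y$ and $P[1]$ lie in $\cX_{s-1}$. Thus $Y$ has no cohomology above degree $e$, and $\Hom(E_b,H^eY)=0$ for $b\leq a$. The composition factors of $E_a$ belong to vertices $b\leq a$, so $\Hom(Y,P_s)=\Hom(H^eY,E_a)=0$.

Let $X'\in\cX_s$ be another object, with triangle $P'\to X'\to Y'$. Every morphism $X\to X'$ extends to a morphism of the two triangles, because $\Hom(P,Y')=0$. We claim that
\begin{equation}\label{unique}
g:X\to X',\quad gp=0,\quad \pi'g=0\qquad\Longrightarrow\qquad g=0 .
\end{equation}
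Indeed, $g=p'g_1$ for some $g_1:X\to P'$. Then $g_1p=0$, since $\Hom(P,p')$ is injective. So $g_1$ factors through $Y$, and hence it vanishes.

We construct by induction a natural isomorphism $\eta:\Phi\to1$ on $\cX_s$ which agrees with $\eta^0$ on the shifted projective modules in $\cX_s$. Suppose this is done for $s-1$. Since $\Phi$ takes \eqref{efface} to a triangle in $\Delta$, there is an isomorphism $\eta_X:\Phi X\to X$ with
\[
\eta_X\Phi(p)=p\,\eta^0_P\qquad\text{and}\qquad \pi\eta_X=\eta_Y\Phi(\pi).
\]
For $f:X\to X'$, the morphism $(f\eta_X+\eta_{X'}\Phi f)\eta_X^{-1}$ satisfies the hypotheses of \eqref{unique}. So $\eta$ is natural. It extends the previous $\eta$, because $P=0$ for $X\in\cX_{s-1}$. If $X$ is an indecomposable shifted projective module in $\cX_s$ but not in $\cX_{s-1}$, then $\eta_X$ is a scalar multiple of $\eta^0_X$. The scalar is $1$, because $p\neq0$ and $\eta_X\Phi(p)=\eta^0_X\Phi(p)$. This completes the induction.

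For $X\in\cD_+$, the maps $\eta_X$ and $\Sigma(\eta_{X[-1]})\,\xi$ differ by a natural automorphism of the identity functor of $\cD_+$. It is trivial on shifted projective modules, so it is trivial by \eqref{unique} and induction on $s$. Thus $\eta$ commutes with the shift and gives the isomorphisms $\Phi t\cong t$.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{1.2}]
Part (1) follows from Theorem \ref{heller} and the last assertion of Proposition \ref{wgood}.

For (2), the left side of \eqref{witness} is $\chi(\varphi)^N$, since $\Theta_V$ is the identity. By \eqref{defw} we get $w_V\neq0$. Since $w$ commutes with $\sh1$, we may rotate $t$ until its four terms lie in $\cD_+$. Suppose that $\Phi:\cD\to(\cD,\Delta_\tau)$ is a triangle functor which is the identity on $\proj A$. By (1) it satisfies the hypotheses of Proposition \ref{rigid}. So $t\cong\Phi t$ lies in both $\Delta$ and $\Delta_\tau$. By Theorem \ref{heller} this means that $w_V=0$, a contradiction.
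\end{proof}

\section{The example}
In this section we construct a directed algebra with an invariant $\nu^{16}[-5]$-trace. The construction starts from an arbitrary directed algebra $C$. We then choose $C$ so that \eqref{witness} holds.

\subsection{The algebra}
Put $\cC=D^b(\modd C)$, with Serre functor $S=-\otimes_C^LC^*$ and Serre trace $\tr_C$. Let $\Gamma$ be the acyclic quiver with $19$ vertices which consists of two paths from $0$ to $15$:
\[
0\xrightarrow{\delta_0}1\xrightarrow{\delta_1}\cdots\xrightarrow{\delta_{14}}15,
\qquad
0\xrightarrow{u_1}\bullet\xrightarrow{u_2}\bullet\xrightarrow{u_3}\bullet\xrightarrow{u_4}15 .
\]
Attach the bimodule $L_\alpha=C^*$ to each arrow $\alpha=\delta_i$, and $L_\alpha=C$ to each arrow $\alpha=u_l$. Let
\[
A=\prod_{i\in\Gamma_0}Ce_i\ \ltimes\ \bigoplus_{\alpha\in\Gamma_1}L_\alpha
\]
be the square-zero extension with $e_jAe_i=L_\alpha$ for each arrow $\alpha:i\to j$. This is a directed algebra.

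A bounded complex $X$ of projective $A$-modules has the form $\bigoplus_iX_i\otimes_Ce_iA$. Its differential makes each $X_i$ a complex of projective $C$-modules, and gives a chain map $\alpha^X:X_i\to X_j\otimes_CL_\alpha[1]$ for each arrow $\alpha:i\to j$. These data are subject to no relations, since products of the $L_\alpha$ vanish. We obtain functors $X\mapsto X_i$ from $\cD$ to $\cC$, and natural transformations
\[
\delta_i:X_i\to SX_{i+1}[1],\qquad u=u_4u_3u_2u_1:X_0\to X_{15}[4].
\]

\begin{lemma}\label{components}
A morphism $g:Y\to\nu X$ in $\cD$ has components in $\cC$,
\[
\lambda_i(g):Y_i\to X_{i-1}\ \ (1\leq i\leq15),\qquad \mu_l(g):Y_{t(u_l)}\to SX_{s(u_l)}\ \ (1\leq l\leq4),
\]
where $s$ and $t$ denote source and target. They are natural in $X$ and $Y$, and they satisfy
\begin{align}
S(\lambda_{i+1})\,\delta_i^Y&=\delta_{i-1}^X\,\lambda_i\qquad(1\leq i\leq14),\label{rel1}\\
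S(u^X)\,S(\lambda_1)\,\delta_0^Y&=\delta_{14}^X\,\lambda_{15}\,u^Y.\label{rel2}
\end{align}
Conversely, if all $u_l^Y$ are invertible in $\cC$, then any morphisms $\lambda_i$ satisfying \eqref{rel1} and \eqref{rel2} are the components of some $g$.
\begin{proof}
The bimodule $e_iA^*e_j$ is $C^*$ if $i=j$, is $L_\alpha^*$ if there is an arrow $\alpha:i\to j$, and is zero otherwise. So a graded map $Y\to X\otimes_AA^*$ consists of graded maps $g_i:Y_i\to SX_i$ together with $\lambda_i$ and $\mu_l$. The only nonzero products of arrow bimodules with $A^*$ are the canonical isomorphisms $L_\alpha^*\otimes_CL_\alpha\to C^*$ and $L_\alpha\otimes_CL_\alpha^*\to C^*$.

Hence $g$ is a chain map if and only if all $\lambda_i$ and $\mu_l$ are chain maps and each $g_i$ is a homotopy between the two sides of the relation at the vertex $i$. At the vertices $1,\dots,14$ this relation is \eqref{rel1}. At the other five vertices the relations are
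\[
S(\lambda_1)\delta_0^Y=\mu_1u_1^Y,\qquad S(u_l^X)\mu_l=\mu_{l+1}u_{l+1}^Y\ \ (1\leq l\leq3),\qquad S(u_4^X)\mu_4=\delta_{14}^X\lambda_{15}.
\]
Together they give \eqref{rel2}. Naturality in $\cC$ is clear from this description.

If the $u_l^Y$ are invertible, then the first four of these five relations determine $\mu_1,\dots,\mu_4$, and the fifth becomes equivalent to \eqref{rel2}. Choosing representatives and homotopies gives $g$.
\end{proof}
\end{lemma}

\subsection{The trace}
Taking $g=1_{\nu X}$ gives natural transformations $\lambda_i:(\nu X)_i\to X_{i-1}$. For $0\leq j\leq14$, let
\[
\Lambda_j:(\nu^{16}X)_{j+1}\longrightarrow(\nu^{15-j}X)_0\xrightarrow{\ u\ }(\nu^{15-j}X)_{15}[4]\longrightarrow X_j[4]
\]
be the composite of $j+1$ maps $\lambda$, the map $u$, and $15-j$ further maps $\lambda$. For $\psi:X\to\nu^{16}X[-5]$, the composite $S(\Lambda_j\psi_{j+1})\delta_j$ is a morphism $X_j\to SX_j$. We define
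\[
\tau_j(\psi)=\tr_C\big(S(\Lambda_j\psi_{j+1})\,\delta_j\big),\qquad \tau=\tau_0+\tau_1+\dots+\tau_{14}.
\]

\begin{proposition}\label{invariant}
The family $\tau$ is an invariant $\nu^{16}[-5]$-trace, and it vanishes on all shifts of projective modules.
\begin{proof}
Each $\tau_j$ is a trace, because $\delta_j$ and $\Lambda_j$ are natural and $\tr_C$ is a trace. It vanishes on shifted projective modules because there $\delta_j=0$.

Let $1\leq j\leq14$. For the object $\nu X$, write $\Lambda_j=\Lambda'\lambda_{j+1}$ with $\Lambda':(\nu^{16}X)_j\to(\nu X)_j[4]$. Then $\lambda_j\Lambda'$ is the map $\Lambda_{j-1}$ for $X$. Using the naturality of $\lambda_{j+1}$, then \eqref{rel1}, and then the trace identity, we find
\begin{align*}
\tau_j(\nu\psi)&=\tr_C\big(S(\Lambda'\psi_j)S(\lambda_{j+1})\delta_j\big)=\tr_C\big(S(\Lambda'\psi_j)\delta_{j-1}\lambda_j\big)\\
&=\tr_C\big(S(\lambda_j\Lambda'\psi_j)\delta_{j-1}\big)=\tau_{j-1}(\psi).
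\end{align*}
For $j=0$ and the object $\nu X$, write $\Lambda_0=\Lambda''u\lambda_1$ with $\Lambda'':(\nu^{16}X)_{15}\to(\nu X)_0$. Then $\lambda_{15}u\Lambda''$ is the map $\Lambda_{14}$ for $X$. In the same way, \eqref{rel2} gives
\begin{align*}
\tau_0(\nu\psi)&=\tr_C\big(S(\Lambda''\psi_{15})S(u)S(\lambda_1)\delta_0\big)=\tr_C\big(S(\Lambda''\psi_{15})\delta_{14}\lambda_{15}u\big)\\
&=\tr_C\big(S(\lambda_{15}u\Lambda''\psi_{15})\delta_{14}\big)=\tau_{14}(\psi).
\end{align*}
So $\nu$ permutes the $\tau_j$ cyclically.
\end{proof}
\end{proposition}

\subsection{The choice of $C$}
Let $B$ be the path algebra of the quiver $A_2$. Let $C'$ be the algebra with radical square zero whose quiver has three vertices and the arrows $0\to1$, $1\to2$ and $0\to2$. From now on
\[
C=B\otimes_kC'.
\]
Then $A$ has $19\cdot6=114$ simple modules. We write $S$ and $\tr$ also for the Serre functors and Serre traces of $B$ and $C'$. Those of $C$ are their tensor products.

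\begin{lemma}\label{chain}
There are objects $O_i\in D^b(\modd C')$ and morphisms $y_i:O_i\to O_{i+1}$ and $\varepsilon_i:O_i\to SO_{i-1}[1]$, for $i\in\mathbb Z$, with the following properties. Replacing $i$ by $i+15$ shifts these data by $[-1]$, and
\[
S(y_{i-1})\,\varepsilon_i=\varepsilon_{i+1}\,y_i,\qquad \tr\big(S(y_{i+14}\cdots y_iy_{i-1})\,\varepsilon_i\big)=1 .
\]
\begin{proof}
The arrows $0\to1\to2$ give a complex of projective $C'$-modules $Q_0\to Q_1\to Q_2$. It resolves a module $K$ with one composition factor at each of the vertices $0$ and $2$. So $\Ext^*(K,K)$ is one-dimensional in degrees $0$ and $2$, and is zero otherwise. By \cite[Theorem 2.1]{KYZ}, the thick subcategory generated by $K$ is equivalent to the derived category of dg $k[z]$-modules with finite dimensional total cohomology, where $\deg z=-1$ and the differential of $k[z]$ is zero.

Let $O$ correspond to $k[z]/(z^3)$. Its two-term resolution shows that $\Hom(O,O[j])=H^j(O)$ for $j\leq1$. Hence $\Hom(O,O[-1])=kz$ and $z^2\neq0$. By Serre duality there is $\varepsilon:O\to SO[2]$ with $\tr(\varepsilon z^2)=1$. The morphisms $S(z)\varepsilon$ and $\varepsilon z$ have the same pairing with $z$, so they are equal.

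Put $O_0=O[1]$ and $O_1=\dots=O_{15}=O$. Put $y_0=z$ and $y_1=\dots=y_{14}=1$, and put $\varepsilon_1=\varepsilon$ and $\varepsilon_2=\dots=\varepsilon_{15}=\varepsilon z$. Extend these data periodically. The first identity follows from $S(z)\varepsilon=\varepsilon z$. The trace in the second identity is $\tr(\varepsilon z^2)$ for every $i$.
\end{proof}
\end{lemma}

\begin{proposition}\label{nonzero}
There are a distinguished triangle in $\cD$ and a chain map $\varphi$ satisfying \eqref{witness} with $N=16$ and $m=5$.
\begin{proof}
The construction of $\tau$ commutes with extension of scalars, so we may assume that $k=\mathbb F_2$.

Let $F_0\to F_1\to F_2\to F_0[1]$ be the triangle formed by the three indecomposable $B$-modules, and let $F$ be its complex. Then $SF_l\cong F_{l+1}$. For $j\in\mathbb Z$, let $U_j$ be the $j$th derived tensor power of the invertible bimodule $B^*$. We have $U_3\cong B[1]$. The objects $F_l$ and $U_j$ have endomorphism ring $\mathbb F_2$. So isomorphisms between them are unique, and we treat them as identities. In particular $F_l\otimes^L_BU_j=F_{l+j}$, compatibly with the differentials of $F$.

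The description of complexes in Section 5.1, and Lemma \ref{components}, hold with the same proofs for complexes of $B$-$A$-bimodules. The components are then complexes of $B$-$C$-bimodules, and $\nu$ and $S$ act on the right. Define such a complex $\mathbf X$ by
\[
\mathbf X_j=U_{-j}\otimes_kO_{-j}\quad(0\leq j\leq15),\qquad \delta_j=1\otimes\varepsilon_{-j}\quad(0\leq j\leq14).
\]
This makes sense because $SU_{-j-1}=U_{-j}$. We have $\mathbf X_{15}[4]=B[-5]\otimes O_0[1][4]=\mathbf X_0$. At the three remaining vertices we place shifts of $\mathbf X_0$, and we let all $u_l$ be the identifications.

Let $\mathbf Y=B^*\otimes^L_B\mathbf X$, and consider the morphisms
\[
\lambda_j=1\otimes y_{-j}:\ \mathbf Y_j=U_{1-j}\otimes O_{-j}\longrightarrow U_{1-j}\otimes O_{1-j}=\mathbf X_{j-1}.
\]
By Lemma \ref{chain} they satisfy \eqref{rel1}, and by periodicity also \eqref{rel2}. So they are the components of a morphism $g:\mathbf Y\to\nu\mathbf X$.

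Put $V^l=F_l\otimes^L_B\mathbf X$. Then $V$ is the complex of a distinguished triangle in $\cD$, with components $(V^l)_j=F_{l-j}\otimes O_{-j}$. The morphisms
\[
\varphi^{l+1}=F_l\otimes^L_Bg:\ V^{l+1}\longrightarrow\nu V^l
\]
form a chain map, and $\lambda_j(\varphi^{l+1})=1\otimes y_{-j}$.

Let $\psi:V^0\to\nu^{16}V^0[-5]$ be the composite in \eqref{witness}. By naturality, $\Lambda_j\psi_{j+1}$ is the composite of sixteen components $\lambda(\varphi^l)$, the map $u$, and one differential of $V$. Therefore
\[
S(\Lambda_j\psi_{j+1})\,\delta_j=a_j\otimes\big(S(y_{14-j}\cdots y_{-j}y_{-j-1})\,\varepsilon_{-j}\big),
\]
where $a_j:F_{-j}\to SF_{-j}$ is composed of isomorphisms and the image under $S$ of one differential of $F$. Thus $a_j\neq0$. Since $\End(F_{-j})=\mathbb F_2$, Serre duality gives $\tr(a_j)=1$. By Lemma \ref{chain} we get $\tau_j(\psi)=1$ for every $j$. Hence $\tau(\psi)=15=1$.
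\end{proof}
\end{proposition}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{1.1}]
Let $A$ and $\tau$ be as above, and put $\cT=(\cD,\Delta_\tau)$. By Proposition \ref{invariant}, Theorem \ref{1.2} applies. By its part (1), the triangles that split off the last term of a complex of projective modules are distinguished in $\cT$. So the $114$ indecomposable projective $A$-modules generate $\cT$, and they form a full strong exceptional collection with endomorphism algebra $A$.

Suppose that $\cT$ is algebraic or topological. By the tilting theorem, in the form of \cite{BK,Ke} or \cite[Theorem 5.1.1]{SS}, the inclusion $\proj A\subseteq\cT$ then extends to a triangle equivalence $K^b(\proj A)\to\cT$. This contradicts Theorem \ref{1.2}(2) and Proposition \ref{nonzero}. Since $D^b(\modd A)$ is algebraic, it is not triangle equivalent to $\cT$.
\end{proof}

\end{document}
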